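# Birational superrigidity of Fano hypersurfaces and complete intersections in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth hypersurface of degree $n+1$ in $\mathbb P^{n+1}$, $n\ge3$, over an algebraically closed field of any characteristic is birationally superrigid. In characteristic zero this is de Fernex's theorem. More generally, we prove superrigidity of every smooth Fano complete intersection of index one, dimension $n$ and codimension $r$ with $2n\ge 11r-6$. Even over $\mathbb C$, this improves Zhuang's range $n\ge10r$. The proof of superrigidity uses neither vanishing theorems of Kodaira type nor resolution of singularities.

## 1. Introduction

Let $k$ be an algebraically closed field. Throughout,
$$X=\{F_1=\dots=F_r=0\}\subset\mathbb P^N,\qquad N=n+r,$$
is a smooth complete intersection of dimension $n\ge3$, with $d_j=\deg F_j\ge2$ and $\sum d_j=N$. Let $H$ be the hyperplane class and let $V=\prod d_j$ be the degree. Then $-K_X\sim H$, and $\operatorname{Pic}X=\mathbb ZH$ by the Grothendieck–Lefschetz theorem.

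A *Mori fibre space* is a contraction $\pi:X'\to T$ of normal projective varieties, of relative Picard number one, such that $\dim T<\dim X'$, the variety $X'$ is $\mathbb Q$-factorial and terminal, and $-K_{X'}$ is $\pi$-ample. We call $X$ *birationally superrigid* if every birational map from $X$ to the total space of a Mori fibre space is an isomorphism.

### Previous results

Over $\mathbb C$, Iskovskikh and Manin [IM] proved superrigidity of smooth quartic threefolds. Pukhlikov [Pu1] proved it for general hypersurfaces of degree $n+1$ and conjectured it for all smooth ones. After work of Pukhlikov, Cheltsov, and de Fernex–Ein–Mustață [dFEM1], the conjecture was proved by de Fernex [dF]. In higher codimension, Suzuki [Su] treated certain multidegrees. The best general result that I know for *all* smooth $X$ is Zhuang's [Zh]: over $\mathbb C$, $X$ is superrigid if $n\ge10r$, and for $r=2$ already if $n\ge12$.

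The proofs in [dF] and [Zh] rely on Nadel vanishing. The positive characteristic analogue of de Fernex's theorem is recorded as open in [Sc, §1], and I know of no later solution.

### Results

**Theorem 1.** Let $k$ have arbitrary characteristic. Put $\nu=n-2r+1$, and assume
$$\nu\ge2\qquad\text{and}\qquad \nu^\nu\ \ge\ V\,(2r+1)^{\nu-2}.\tag{$*$}$$
Then $X$ is birationally superrigid and is not ruled. In particular, $X$ is not rational and $\operatorname{Bir}X=\operatorname{Aut}X$.

Condition $(*)$ holds whenever $2n\ge11r-6$. This includes **all smooth hypersurfaces of degree $n+1$ in $\mathbb P^{n+1}$ with $n\ge3$**, and all $X$ of codimension two with $n\ge8$.

No generality assumption is made, and no characteristic is excluded. I claim no novelty for quartic threefolds, where the classical method needs no vanishing theorem.

**Corollary 2.** If $k=\mathbb C$ and $2n\ge11r-6$, then $X$ is K-stable.

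This was known for $n\ge10r$ [Zh]. Other known cases include hypersurfaces, by Fujita, and hypersurfaces in quadrics [Hu]. See [CDD] for general complete intersections.

### Method

The local step of the proof resembles an idea of Ishii [Is]. She treats log discrepancies on a smooth surface in characteristic $p$ by combining inversion of adjunction with a replacement of the given ideals by monomial ideals, for which the characteristic plays no role. Her replacement uses Kawakita's theorem [Ka] that the relevant divisor comes from a weighted blow-up.

That theorem fails in higher dimension, but a one-sided version survives. On a smooth slice, a divisorial valuation can be replaced by a monomial valuation, of controlled log discrepancy, whose valuation ideals contain the relevant initial ideals (§3). This gives a local inequality of the type proved in [dFEM2] and [TW].

To apply it, we need many forms of large valuation with few common zeros. The main new ingredient, Proposition 5.1, produces them by a Frobenius iteration, and so replaces Nadel vanishing. We also prove the multiplicity bound of Pukhlikov and Suzuki in all characteristics (§4). The device of doubling the mobile boundary comes from [dF] and [Zh].

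## 2. Conventions and the Frobenius trace

Let $R=\bigoplus_j R_j$, where $R_j=H^0(X,\mathcal O(j))$, be the homogeneous coordinate ring of $X$.

A *divisorial valuation* is $v=\operatorname{ord}_E$, where $E$ is a prime divisor on a normal variety $Y$ with a birational morphism $Y\to X$. We use the following notation for such a $v$:

- $A=1+\operatorname{ord}_E K_{Y/X}\ge1$ is its log discrepancy;
- $C\subset X$ is its centre;
- $\gamma=\dim C$.

Sections of line bundles are evaluated in local trivializations.

We use Bézout's inequality in the following form [Fu, §§12.2–12.3]. Intersect a projective variety $Y$ of dimension $l$ with hypersurfaces $D_1,\dots,D_l$. Then the sum of the lengths of the intersection at its isolated points in the smooth locus of $Y$ is at most $\deg Y\prod\deg D_i$. Equality holds if the intersection is finite and lies in the smooth locus.

**In §§2, 3 and 5, the field $k$ has characteristic $p>0$, and $q$ denotes a power of $p$.**

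If $x_1,\dots,x_n$ are local coordinates at a closed point $y$, put $\mathfrak m_y^{[q]}=(x_1^q,\dots,x_n^q)$. The socle of $\mathcal O_{X,y}/\mathfrak m_y^{[q]}$ is spanned by $(x_1\cdots x_n)^{q-1}$.

Let $\operatorname{Tr}$ be the trace of the $q$-th power Frobenius on rational $n$-forms, that is, the iterated Cartier operator [BK, §1.3]. It depends only on the function field. It satisfies $\operatorname{Tr}(h^q\eta)=h\operatorname{Tr}\eta$, and it preserves regular forms on any smooth model. Write
$$\operatorname{Tr}(f\,dx)=T(f)\,dx,\qquad dx=dx_1\wedge\dots\wedge dx_n .$$
For $f\in\mathcal O_{X,y}$, the value $T(f)(y)^q$ is the coefficient of $(x_1\cdots x_n)^{q-1}$ in $f$.

If $\eta$ has order $i$ along $E$, then $\operatorname{Tr}\eta$ has order at least $\lfloor i/q\rfloor\ge (i+1)/q-1$. For $y\in C$, the form $f\,dx$ has order $v(f)+A-1$ along $E$. Hence
$$q\,v(T(f))\ \ge\ v(f)-(q-1)A.\tag{2.1}$$

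Since $\omega_X=\mathcal O(-1)$, the projection formula turns the trace into maps
$$T_q:R_{(j+1)q-1}\longrightarrow R_j .$$
Locally, $T_q$ is multiplication by a unit followed by $T$. We obtain the following.

**Lemma 2.1.** For $f\in R_{(j+1)q-1}$ we have $v(T_qf)\ge v(f)/q-A$. If $f$ spans the socle of $\mathcal O_{X,y}/\mathfrak m_y^{[q]}$, then $(T_qf)(y)\ne0$. $\square$

The next lemma plays the role of inversion of adjunction.

**Lemma 2.2.** Let $x$ be a smooth closed point of $C$. Let $z_1,\dots,z_u$ be part of a system of local coordinates on $X$ at $x$, with $\gamma\le u\le n$. If $f\in\mathcal O_{X,x}$ and $f\notin\mathfrak m_x^{[q]}+(z_1,\dots,z_u)$, then
$$v(f)\le(q-1)(A-u+\gamma).$$
In particular, $A\ge n-\gamma$.

*Proof.* First let $f'\in\mathcal O_{X,x}\setminus\mathfrak m_x^{[q]}$. Some multiple $f'h$ spans the socle, so $T(f'h)$ is a unit at $x$. By (2.1),
$$v(f')\le v(f'h)\le(q-1)A .$$

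The hypothesis gives $f\,(z_1\cdots z_u)^{q-1}\notin\mathfrak m_x^{[q]}$. Write $\mathfrak m_x=I_C+(y_1,\dots,y_\gamma)$. A monomial in the $y_i$ of degree greater than $\gamma(q-1)$ lies in $\mathfrak m_x^{[q]}$. Therefore
$$\mathfrak m_x^{u(q-1)}\subset I_C^{(u-\gamma)(q-1)}+\mathfrak m_x^{[q]}.$$
So there is $g\in I_C^{(u-\gamma)(q-1)}$ with $fg\notin\mathfrak m_x^{[q]}$. Since $v(I_C)\ge1$, the first paragraph applied to $f'=fg$ gives the inequality. For the last assertion take $u=n$ and $f=1$. $\square$

## 3. Passing to a monomial valuation

For $0\neq f\in\mathcal O=k[[x_1,\dots,x_d]]$, let $\alpha(f)\in\mathbb N^d$ be the exponent of its smallest monomial in the graded lexicographic order. Then $\alpha(ff')=\alpha(f)+\alpha(f')$. For a tuple $f_1,\dots,f_d$ we write $f^\beta=\prod f_i^{\beta_i}$.

The numerical conclusion of the next lemma is a form of the Takagi–Watanabe inequality [TW]; compare [dFEM2].

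**Lemma 3.1.** Let $f_1,\dots,f_d$ be a system of parameters of $(\mathcal O,\mathfrak m)$, of colength $L$. Let $a_1,\dots,a_d,b$ be positive real numbers. Suppose that for all $q$ and all $\beta\in\mathbb N^d$,
$$f^\beta\notin\mathfrak m^{[q]}\ \Longrightarrow\ \langle a,\beta\rangle\le bq .$$
Then $\prod a_i\le L\,(b/d)^d$.

*Proof.* Let $I_t$ be the ideal generated by the $f^\beta$ with $\langle a,\beta\rangle\ge t$. Then $I_tI_{t'}\subset I_{t+t'}$, and $I_t\subset\mathfrak m^{[q]}$ for $t>bq$. We first find $w\in\mathbb R^d_{\ge0}$ such that
$$\sum w_i=b,\qquad \langle w,\alpha(f)\rangle\ge t\quad\text{for all }t>0\text{ and }0\ne f\in I_t.\tag{3.1}$$

For such an $f$, put $M=\max_i\alpha_i(f)>0$ and $j=\lfloor(q-1)/M\rfloor$. The smallest monomial of $f^j$ is not in $\mathfrak m^{[q]}$, so $jt\le bq$. Letting $q\to\infty$ gives $t\le bM$. Thus the closure $P$ of the set
$$\{\alpha(f)/t:\ t>0,\ 0\ne f\in I_t\}$$
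is disjoint from the open convex set $U=(-\infty,1/b)^d$.

The set $P$ is convex. Indeed, the products $f^if'^j$ give points dense in the segment joining $\alpha(f)/t$ to $\alpha(f')/t'$. So there is $w\neq0$ with $\sup_U\langle w,\cdot\rangle\le\inf_P\langle w,\cdot\rangle$. Necessarily all $w_i\ge0$. If we scale $w$ so that $\sum w_i=b$, the supremum equals $1$. This proves (3.1).

By (3.1), the monomials $x^\alpha$ with $\langle w,\alpha\rangle<t$ are linearly independent in $\mathcal O/I_t$. On the other hand, $\mathcal O/I_t$ has a filtration by quotients of $\mathcal O/(f_1,\dots,f_d)$, one for each $\beta$ with $\langle a,\beta\rangle<t$. Hence
$$\#\{\alpha:\langle w,\alpha\rangle<t\}\ \le\ L\cdot\#\{\beta:\langle a,\beta\rangle<t\}.$$
So all $w_i$ are positive, and letting $t\to\infty$ gives $\prod a_i\le L\prod w_i$. Finally, $\prod w_i\le(b/d)^d$ by the inequality of arithmetic and geometric means. $\square$

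**Corollary 3.2.** In the setting of Lemma 2.2, let $d=n-u\ge1$. Let $f_1,\dots,f_d\in\mathcal O_{X,x}$ satisfy $v(f_i)>0$. If $(z_1,\dots,z_u,f_1,\dots,f_d)$ has finite colength $L$, then
$$\prod_{i=1}^d v(f_i)\le L\Big(\frac{A-u+\gamma}{d}\Big)^d .$$

*Proof.* Apply Lemma 3.1 to the completion of $\mathcal O_{X,x}/(z)$, with $a_i=v(f_i)$ and $b=A-u+\gamma\ge d$. Its hypothesis is Lemma 2.2. $\square$

**Corollary 3.3.** Let $e\in\{1,2\}$, and let $g_1,\dots,g_e\in R_m$ cut out a subscheme $B\subset X$ of codimension $e$. Let $y$ be a closed point with $y\notin B$ or $\operatorname{mult}_yB\le m^e$. Let $0<c<e$. Then for all large $q$ there is $\beta\in\mathbb N^e$ with
$$|\beta|=\lceil cq/m\rceil\qquad\text{and}\qquad g^\beta\notin\mathfrak m_y^{[q]}.\tag{3.2}$$

*Proof.* If $y\notin B$, take a power of a $g_i$ that does not vanish at $y$.

Otherwise choose general local coordinates $z_1,\dots,z_n$ at $y$. Since $B$ is Cohen–Macaulay, the ideal $(z_1,\dots,z_{n-e},g_1,\dots,g_e)$ has colength $L=\operatorname{mult}_yB\le m^e$. So $m^e>L(c/e)^e$.

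Apply Lemma 3.1 modulo $z_1,\dots,z_{n-e}$, with $a_i=m$ and $b=c$. Its conclusion fails, so there are $q_0$ and $\beta_0$ with $m|\beta_0|>cq_0$ and $g^{\beta_0}\notin\mathfrak m_y^{[q_0]}$. For $q\ge q_0$ we then have $g^{(q/q_0)\beta_0}\notin\mathfrak m_y^{[q]}$. Take any $\beta\le(q/q_0)\beta_0$ with $|\beta|=\lceil cq/m\rceil$. $\square$

## 4. The multiplicity bound

In characteristic zero, the next result is due to Pukhlikov [Pu2, Proposition 5] for hypersurfaces; see Suzuki [Su, Proposition 2.1] for complete intersections. We use their cone construction. In characteristic $p$ the resulting intersections need not be transversal, and Step 3 deals with this.

**Proposition 4.1.** Let $e\in\{1,2\}$, and let $g_1,\dots,g_e\in R_m$ cut out a subscheme $B\subset X$ of codimension $e$. There is a closed set $Z\subset B$ with $\dim Z\le er-1$ such that $\operatorname{mult}_yB\le m^e$ for all closed points $y\in B\setminus Z$.

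*Proof.* Let $S\subset B$ be a closed subvariety, and let $\mathcal I$ be the ideal of the diagonal $S\subset S\times B$. Apply generic flatness to the finitely generated $\mathcal O_S$-algebra $\bigoplus\mathcal I^i/\mathcal I^{i+1}$. We get a dense smooth open set $S^\circ\subset S$ on which every $\mathcal I^i/\mathcal I^{i+1}$ is locally free, say of rank $h(i)$.

Over $S^\circ$ the formation of these sheaves commutes with base change. So $h$ is the Hilbert function of $\mathcal O_{B,y}$ for every closed point $y\in S^\circ$. In particular, $\operatorname{mult}_yB$ has a constant value $\mu$ on $S^\circ$.

It suffices to prove $\mu\le m^e$ when $\dim S=er$. Indeed, let $Z$ be the closure of the set of points of multiplicity greater than $m^e$. By the preceding paragraph, the multiplicity exceeds $m^e$ on a dense open subset of each component of $Z$. A component of dimension at least $er$ would therefore contain an $S$ of dimension $er$ with $\mu>m^e$.

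*Step 1: the residual scheme.* Use coordinates $(x,t)=(x_0,\dots,x_N,t_1,\dots,t_e)$ on $\mathbb P^{N+e}$. Let $\widehat S\subset\mathbb P^{N+e}$ be the cone over $S$ with vertex $\{x=0\}$. It has dimension $er+e$ and degree $\deg S$. We identify $S$ with $\widehat S\cap\{t=0\}$. The cone is smooth along $S^\circ$.

Given vectors $o_1,\dots,o_e\in k^{N+1}$, put
$$x^{(i)}=x+t_1o_1+\dots+t_io_i,\qquad G_{ij}=\frac{F_j(x^{(i)})-F_j(x^{(i-1)})}{t_i},$$
where $x^{(0)}=x$. Each $G_{ij}$ is a form of degree $d_j-1$. Let $Q\subset\widehat S$ be the subscheme cut out by the $er$ forms $G_{ij}$. All the $F_j(x^{(i)})$ vanish on $Q$.

Let $Q^\circ\subset Q$ be the open set where all of $x^{(0)},\dots,x^{(e)}$ are nonzero. It carries two morphisms,
$$\varphi=[x]:Q^\circ\to S,\qquad \psi=[x^{(e)}]:Q^\circ\to X .$$
They agree on the subscheme $\Sigma=Q\cap\{t=0\}\subset Q^\circ$.

*Step 2: for general $o_i$, the sets $\Sigma$ and $\psi^{-1}(B)$ are finite, and $\Sigma\subset S^\circ$.* Fix $(x,t)\in\widehat S$ with $x\ne0$. We count the conditions on $o_1,\dots,o_e$, chosen in turn, for this point to lie in $Q^\circ$. Suppose that $[x^{(i-1)}]\in X$.

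- If $t_i=0$, the vector $o_i$ must lie in the kernel of the Jacobian matrix of $(F_j)$ at $x^{(i-1)}$. Since $X$ is smooth, this has codimension $r$.
- If $t_i\ne0$, the map $o_i\mapsto x^{(i)}$ is an affine isomorphism. The condition $[x^{(i)}]\in X$ has codimension $r$, and the condition $[x^{(i)}]\in B$ has codimension $r+e$.

Thus lying in $\Sigma$ imposes $er$ conditions. Since $\dim S=er$ and $\dim(S\setminus S^\circ)<er$, the set $\Sigma$ is finite and lies in $S^\circ$ for general $o_i$.

If $t\ne0$, then $x^{(e)}=x^{(i)}$ for the last $i$ with $t_i\ne0$. So lying in $\psi^{-1}(B)$ imposes $er+e=\dim\widehat S$ conditions. This proves the claim.

Fix such general $o_i$. For $y\in\Sigma$, put $\Lambda_y=\mathcal O_{Q,y}$. The $G_{ij}$ and $t_i$ form a system of parameters of the regular ring $\mathcal O_{\widehat S,y}$. Hence $\Lambda_y$ is Cohen–Macaulay of dimension $e$, with parameter ideal $\mathfrak t=(t_1,\dots,t_e)$. Put $P=\deg S\cdot\prod_j(d_j-1)^e>0$. Bézout's theorem on $\widehat S$ gives
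$$\sum_{y\in\Sigma}\operatorname{length}\Lambda_y/\mathfrak t=P,\qquad 
\sum_{y\in\Sigma}\operatorname{length}\Lambda_y/(\psi^*g_1,\dots,\psi^*g_e)\le m^eP.\tag{4.1}$$

*Step 3: a local inequality.* Fix $y\in\Sigma$ and write $\Lambda=\Lambda_y$. We claim that
$$\operatorname{length}\Lambda/(\psi^*g_1,\dots,\psi^*g_e)\ \ge\ \mu\cdot\operatorname{length}\Lambda/\mathfrak t.\tag{4.2}$$

Let $\Omega=\mathcal O_{Q\times B,(y,y)}$. This is a Cohen–Macaulay ring of dimension $n$. Let $z_1,\dots,z_n$ be local coordinates on $X$ at $y$, regarded as functions on the second factor. Consider the ideals
$$I=(z_i-\varphi^*z_i)_{i\le n},\qquad \mathfrak q=(z_i-\psi^*z_i)_{i\le n}$$
of $\Omega$. The first defines the graph of $\varphi$. The second satisfies $\Omega/\mathfrak q=\Lambda/(\psi^*g_1,\dots,\psi^*g_e)$, so it is a parameter ideal.

Since $\varphi$ and $\psi$ agree on $\Sigma$, we have $\mathfrak q\subset I+\mathfrak t\Omega$. Writing $\operatorname{mult}$ for Samuel multiplicity, we get
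$$\operatorname{length}\Omega/\mathfrak q=\operatorname{mult}(\mathfrak q)\ge \operatorname{mult}(I+\mathfrak t\Omega).$$

By base change along $\varphi$, the module $I^i/I^{i+1}$ is free of rank $h(i)$ over $\Lambda$. So the $I$-adic filtration of $\Omega/I^l$ splits over $\Lambda$, and
$$\operatorname{length}\Omega/(I+\mathfrak t\Omega)^l=\sum_{i<l}h(i)\operatorname{length}\Lambda/\mathfrak t^{\,l-i}.$$
As $i\to\infty$,
$$h(i)\sim\frac{\mu\, i^{n-e-1}}{(n-e-1)!},\qquad \operatorname{length}\Lambda/\mathfrak t^{\,i}\sim \operatorname{length}(\Lambda/\mathfrak t)\,\frac{i^e}{e!}.$$
Hence $\operatorname{mult}(I+\mathfrak t\Omega)=\mu\cdot\operatorname{length}\Lambda/\mathfrak t$, which proves (4.2).

Together, (4.1) and (4.2) give $\mu\le m^e$. $\square$

## 5. Producing forms of large valuation

Frobenius traces are a familiar source of sections; see for example [CTX]. Here we feed the sections obtained back into the construction. The resulting bound depends on the dimension of the bad locus, and not on $n$.

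Fix a divisorial valuation $v$ and a closed set $Z\subset X$. Call a real number $t\ge0$ *admissible* if, for some $D\ge1$, the linear system
$$\{f\in R_D:\ v(f)\ge tD\}$$
has no base points outside $Z$. The number $0$ is admissible, and so is every nonnegative number smaller than an admissible one.

**Proposition 5.1.** Suppose $\dim Z\le s-1$, where $1\le s\le n$. Let $g_1,\dots,g_e\in R_m$ satisfy $v(g_i)\ge ma$. Let $c>0$ satisfy $ca>A$. Assume that for every closed point $y\notin Z$ and all large $q$, some $\beta$ satisfies (3.2). Then every $t$ with
$$0\le t<\frac{ca-A}{c+s-1}$$
is admissible.

*Proof.* Put $\lambda=c+s-1$ and fix an integer $j>n+c$. We show that if $t$ is admissible, then so is
$$t'=\Big(1-\frac\lambda j\Big)t+\frac{ca-A}{j}.$$
This suffices: since $0<\lambda<j$, the iterates starting from $0$ converge to $(ca-A)/\lambda$.

Let $J\subset R_D$ be a linear system witnessing the admissibility of $t$. Fix a closed point $y\notin Z$. We must find $f\in R_j$ with $f(y)\ne0$ and $v(f)\ge jt'$.

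*Step 1: a replacement rule.* Choose a linear form $\ell_0$ with $\ell_0(y)\ne0$, and general linear forms $\ell_1,\dots,\ell_n$ vanishing at $y$. The $\ell_i/\ell_0$ are local coordinates at $y$. Since $y\notin Z$ and $\dim Z<s$, we have $Z\cap\{\ell_1=\dots=\ell_s=0\}=\emptyset$.

So $J$ and $\ell_1,\dots,\ell_s$ have no common zero on $X$. By the graded Nakayama lemma, $R$ is a finite module over the subalgebra $k[J,\ell_1,\dots,\ell_s]$. Choose homogeneous module generators, of degrees at most $b$. Expanding an element in these generators and discarding the terms that involve $\ell_1,\dots,\ell_s$, we obtain:

> (R) Every $h\in R_i$ is congruent modulo $(\ell_1,\dots,\ell_s)$ to some $h'\in R_i$ with $v(h')\ge t(i-b)$.

Below, $q$ is large and the implied constants are independent of $q$.

*Step 2: reaching the socle.* Let $g=g^\beta$ be as in (3.2). Then
$$cq\le\deg g<cq+m,\qquad v(g)\ge caq .$$
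Choose a monomial $M$ in $\ell_1,\dots,\ell_s$ of maximal degree such that $gM\notin\mathfrak m_y^{[q]}$. Then $\deg M\le s(q-1)$, and
$$gM\ell_i\in\mathfrak m_y^{[q]}\qquad(1\le i\le s).\tag{5.1}$$

Next choose a monomial $h_0$ in $\ell_{s+1},\dots,\ell_n$ of maximal degree such that $gMh_0\notin\mathfrak m_y^{[q]}$. Modulo $\mathfrak m_y^{[q]}$, this product is killed by all of $\ell_1,\dots,\ell_n$, so it spans the socle. Its degree is at most $(c+n)q+m$, which is at most $(j+1)q-1$ for large $q$.

Multiply $h_0$ by a power of $\ell_0$ to obtain $h$ with $\deg(gMh)=(j+1)q-1$. Then $gMh$ still spans the socle, and
$$\deg h\ge(j+1-c-s)q-O(1)=(j-\lambda)q-O(1).$$

*Step 3: replacing $h$ and taking the trace.* Let $h'$ be given by (R). By (5.1),
$$gMh'\equiv gMh\pmod{\mathfrak m_y^{[q]}}.$$
Put $f=T_q(gMh')\in R_j$. By Lemma 2.1, $f(y)\ne0$ and
$$v(f)\ \ge\ \frac{v(g)+v(h')}{q}-A\ \ge\ ca+t(j-\lambda)-A-O(1/q)\ =\ jt'-O(1/q).$$
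The number $v(f)$ is an integer, and $jt'$ does not depend on $q$. So $v(f)\ge jt'$ once $q$ is large. $\square$

## 6. The discrepancy estimates

**Proposition 6.1.** Let $\operatorname{char}k>0$ and $e\in\{1,2\}$. Assume $d:=n-er+1\ge e$. Let $g_1,\dots,g_e\in R_m$ cut out a subscheme $B$ of codimension $e$. Let $v$ be a divisorial valuation, and put $a=\min_iv(g_i)/m$. If $ea>A$, then $\gamma\le er-1$ and
$$a^e\Big(\frac{ea-A}{er+e-1}\Big)^{d-e}\ \le\ V\Big(\frac{A-er+1+\gamma}{d}\Big)^d.\tag{6.1}$$

*Proof.* Take $Z$ from Proposition 4.1 and put $s=er$. Choose $c$ with $A/a<c<e$, and $t$ with $0<t<(ca-A)/(c+s-1)$.

By Corollary 3.3 and Proposition 5.1, there is a linear system $J\subset R_D$ with base locus in $Z$, all of whose members satisfy $v\ge tD$. These members vanish on $C$. Hence $C\subset Z$ and $\gamma\le s-1$.

Choose a smooth closed point $x$ of $C$, and general linear forms $\ell_1,\dots,\ell_{s-1}$ vanishing at $x$. They give part of a system of local coordinates at $x$. Their common zero set meets $Z$ in a finite set, and meets $B$ in dimension $d-e$.

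Therefore, for general $f_{e+1},\dots,f_d\in J$, the $n$ forms
$$\ell_1,\dots,\ell_{s-1},\quad g_1,\dots,g_e,\quad f_{e+1},\dots,f_d$$
have finitely many common zeros on $X$, one of which is $x$. By Bézout's theorem, their colength at $x$ is at most $Vm^eD^{d-e}$. Corollary 3.2 with $u=s-1$ gives
$$(ma)^e(tD)^{d-e}\le Vm^eD^{d-e}\Big(\frac{A-s+1+\gamma}{d}\Big)^d .$$
Cancel $m^eD^{d-e}$. Then let $t\to(ca-A)/(c+s-1)$ and $c\to e$. $\square$

**Lemma 6.2.** If $2n\ge11r-6$, then $(*)$ holds.

*Proof.* The hypothesis says that $\nu\ge\nu_0:=\frac72r-2$.

For $r=1$ we have $\nu\ge2$ and $V=\nu+2$. Then $(*)$ is an equality for $\nu=2$. For $\nu\ge3$ it follows from $\nu^2\ge\nu+2$ and $\nu^{\nu-2}\ge3^{\nu-2}$.

Let $r\ge2$. We have $V\le(N/r)^r$ and $N=\nu+3r-1$. So it suffices to show that
$$\Phi(\nu):=2\log(2r+1)+\nu\log\frac{\nu}{2r+1}-r\log\frac{\nu+3r-1}{r}\ \ge\ 0 .$$
Note that $\nu_0\ge2r+1$, and that for $\nu\ge2r+1$,
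$$\Phi'(\nu)=1+\log\frac\nu{2r+1}-\frac r{\nu+3r-1}>0 .$$

For $r=2$ we have $\nu\ge5$ and $\Phi(5)=0$.

For $r=3$ we have $\nu\ge9$, and $\Phi(9)>0$ because $9^9>182\cdot7^7>(17/3)^3\,7^7$.

For $r\ge4$ we use $\frac74(2r+1)=\nu_0+\frac{15}4$ and $\log(1+z)\le z$ to get
$$\nu_0\log\frac{\nu_0}{2r+1}\ge\nu_0\log\frac74-\frac{15}4,\qquad r\log\Big(\frac{13}2-\frac3r\Big)\le r\log\frac{13}2-\frac6{13}.$$
Hence $\Phi(\nu_0)\ge2\log(2r+1)+0.08\,r-4.41>0$. $\square$

**Theorem 6.3.** Let $k$ have arbitrary characteristic, let $v$ be a divisorial valuation, and let $m\ge1$.

1. Assume $(*)$. If $g_1,g_2\in R_m$ define divisors without a common component, then $\min_i v(g_i)\le m(A-1)$.
2. Assume $2n\ge11r-6$. If $0\ne g\in R_m$, then $v(g)<2mA$.

*Proof.* *Reduction to positive characteristic.* Suppose there is a counterexample in characteristic zero. Shrink $Y$ around the generic point of $E$ so that:

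- $Y$ and $E$ are smooth;
- $K_{Y/X}=(A-1)E$;
- the divisors of the given forms pull back to multiples of $E$.

Spread these data out over a finitely generated $\mathbb Z$-subalgebra of $k$. After localizing this algebra, every geometric fibre has the same properties and the same numerical data. A geometric fibre over a closed point is then a counterexample in positive characteristic. So we may assume $\operatorname{char}k>0$.

*Proof of (1).* Put $a=\min_i v(g_i)/m$ and suppose that $a>A-1$. Then both $g_i$ vanish on $C$, so $\gamma\le n-2$.

We first show that $\gamma\le r-1$. Otherwise, Proposition 4.1 with $e=1$ gives a smooth closed point $x$ of $C$ at which $g_1$ has multiplicity at most $m$. Corollary 3.2, with $u=n-1$ and general local coordinates, gives
$$ma\le v(g_1)\le m(A-n+1+\gamma)\le m(A-1),$$
which is a contradiction.

By Lemma 2.2, $A\ge n-r+1=\nu+r\ge3$. Hence $2a-A>A-2>0$. Apply (6.1) with $e=2$ and $d=\nu$. Using $a>A-1$ and $\gamma\le r-1$, we obtain
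$$(A-1)^2\Big(\frac{A-2}{2r+1}\Big)^{\nu-2}<V\Big(\frac{A-r}{\nu}\Big)^\nu.\tag{6.2}$$

If $r\ge2$, then $0<A-r\le A-2$. So (6.2) gives $\nu^\nu<V(2r+1)^{\nu-2}$, contradicting $(*)$.

If $r=1$, then $V=\nu+2$ and $A\ge\nu+1$. Thus $(A-2)/(A-1)\ge(\nu-1)/\nu$, and (6.2) gives
$$\nu^2\Big(\frac{\nu-1}3\Big)^{\nu-2}<\nu+2 .$$
For $\nu=2$ this reads $4<4$. For $\nu=3$ it reads $6<5$. For $\nu\ge4$ it implies $\nu^2<\nu+2$. All three are false.

*Proof of (2).* Suppose that $a=v(g)/m\ge2A$. Apply (6.1) with $e=1$ and $d=\nu+r$. It gives $2A\,(A/r)^{d-1}\le V(A/d)^d$, that is,
$$2d^d\le Vr^{d-1}.$$
But $\nu\ge\frac72r-2\ge r$, so $d\ge2r$. By Lemma 6.2 and $2^r\ge r$,
$$d^d\ge\nu^\nu(2r)^r\ge Vr^{\nu-2}\,r^{r+1}=Vr^{d-1}.$$
This is a contradiction. $\square$

## 7. Proofs of the main results

**Proof of Theorem 1.** The numerical assertion is Lemma 6.2. The rest follows from Theorem 6.3(1) by the Noether–Fano argument. We include that argument to show that it needs no resolution of singularities.

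Let $\chi:X\dashrightarrow X'$ be a birational map to a normal projective variety. Let $Y$ be the normalization of its graph, with projections $\sigma:Y\to X$ and $\sigma':Y\to X'$. Let $|L'|$ be a base point free linear system of positive dimension on $X'$. Its strict transform is a system $\mathcal M\subset|mH|$ without fixed components, for some $m\ge1$.

By Theorem 6.3(1), applied to two general members of $\mathcal M$, and since $K_X+H\sim0$,
$$K_Y+\tfrac1m\sigma'^*L'\ \sim_{\mathbb Q}\ \sum_{E\ \sigma\text{-exceptional}}\Big(A(\operatorname{ord}_E)-1-\tfrac1m\operatorname{ord}_E\mathcal M\Big)E\ \ge\ 0 .$$
Pushing forward to $X'$, we find that
$$K_{X'}+\tfrac1mL'\ \text{ is $\mathbb Q$-linearly equivalent to an effective divisor.}\tag{7.1}$$

Suppose that $X'=T\times\mathbb P^1$ with $T$ normal and projective. Take $L'$ to be the pullback of a very ample divisor on $T$. The class in (7.1) has degree $-2$ on a general fibre $\mathbb P^1$, which is impossible. So $X$ is not ruled.

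Now let $\pi:X'\to T$ be a Mori fibre space. Choose a very ample divisor
$$L'=-m'K_{X'}+\pi^*G,$$
where $m'>0$ and $G$ is very ample on $T$. If $T$ is a point, take $G=0$.

The curves contracted by $\pi$ cover $X'$, so one of them is not contained in the effective divisor of (7.1). Intersecting with it gives $m\le m'$.

Since $X'$ is terminal, the divisor $F'=K_Y-\sigma'^*K_{X'}$ is effective, and its support contains every $\sigma'$-exceptional divisor. Push the relation
$$K_Y+\tfrac1{m'}\sigma'^*L'\sim_{\mathbb Q}F'+\tfrac1{m'}\sigma'^*\pi^*G$$
forward to $X$. This gives
$$\Big(\frac m{m'}-1\Big)H\ \sim_{\mathbb Q}\ \sigma_*F'+\tfrac1{m'}\,\sigma_*\sigma'^*\pi^*G .$$
The left side has degree at most $0$. Both terms on the right have nonnegative degree, and the second has positive degree if $\dim T>0$. So $T$ is a point and $\sigma_*F'=0$. In particular, $\rho(X')=1$, and every $\sigma'$-exceptional divisor is $\sigma$-exceptional.

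Conversely, suppose that a prime divisor $E$ is $\sigma$-exceptional but not $\sigma'$-exceptional. Then $E'=\sigma'_*E$ is ample, because $X'$ is $\mathbb Q$-factorial of Picard number one. So a multiple of $\sigma'^*E'$ moves. But $\sigma'^*E'$ is effective and $\sigma$-exceptional, which is a contradiction.

Thus $\chi$ is an isomorphism in codimension one, and so it identifies the anticanonical rings of $X$ and $X'$. Both anticanonical divisors are ample, so $\chi$ is an isomorphism. $\square$

**Proof of Corollary 2.** We use the following theorem of Stibitz and Zhuang [SZ]. A birationally superrigid complex Fano variety $X$ is K-stable if $\operatorname{lct}(X;D)>\frac12$ for every effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}-K_X$.

Our $X$ is superrigid by Theorem 1. Any such $D$ equals $\frac1m\operatorname{div}(g)$ for some $m$ and some $g\in R_m$. Its log canonical threshold equals $mA/v(g)$ for some divisorial valuation $v$. By Theorem 6.3(2), this exceeds $\frac12$. $\square$

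## References

- [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
- [CDD] L. Campo, K. DeVleming, T. Duarte Guerreiro, *K-stability of complete intersections*, arXiv:2608.09293.
- [CTX] P. Cascini, H. Tanaka, C. Xu, *On base point freeness in positive characteristic*, Ann. Sci. Éc. Norm. Supér. 48 (2015).
- [dF] T. de Fernex, *Birationally rigid hypersurfaces*, Invent. Math. 192 (2013); erratum, Invent. Math. 203 (2016).
- [dFEM1] T. de Fernex, L. Ein, M. Mustață, *Bounds for log canonical thresholds with applications to birational rigidity*, Math. Res. Lett. 10 (2003).
- [dFEM2] T. de Fernex, L. Ein, M. Mustață, *Multiplicities and log canonical threshold*, J. Algebraic Geom. 13 (2004).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [Hu] Y. Hu, *K-stability of a class of smooth Fano complete intersections*, arXiv:2610.03311.
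- [IM] V. A. Iskovskikh, Yu. I. Manin, *Three-dimensional quartics and counterexamples to the Lüroth problem*, Mat. Sb. 86 (1971).
- [Is] S. Ishii, *The minimal log discrepancies on a smooth surface in positive characteristic*, arXiv preprint, May 2019.
- [Ka] M. Kawakita, *Divisors computing the minimal log discrepancy on a smooth surface*, Math. Proc. Cambridge Philos. Soc. 163 (2017).
- [Pu1] A. V. Pukhlikov, *Birational automorphisms of Fano hypersurfaces*, Invent. Math. 134 (1998).
- [Pu2] A. V. Pukhlikov, *Birationally rigid Fano hypersurfaces*, Izv. Math. 66 (2002); arXiv:math/0201302.
- [Sc] S. Schreieder, *Variation of stable birational types in positive characteristic*, Épijournal Géom. Algébrique 3 (2019), Article 20.
- [Su] F. Suzuki, *Birational rigidity of complete intersections*, Math. Z. 285 (2017); arXiv:1507.00285.
- [SZ] C. Stibitz, Z. Zhuang, *K-stability of birationally superrigid Fano varieties*, Compos. Math. 155 (2019).
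- [TW] S. Takagi, K.-i. Watanabe, *On F-pure thresholds*, J. Algebra 282 (2004).
- [Zh] Z. Zhuang, *Birational superrigidity and K-stability of Fano complete intersections of index one*, with an appendix by Z. Zhuang and C. Stibitz, Duke Math. J. 169 (2020); arXiv:1802.08389.
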